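\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\softo}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\sparse}{\mathsf{Sparse}}
\newcommand{\val}{\mathrm{val}}

\title{\bf Hamming distances and sparse matrix multiplication\\ beyond the heavy/light tradeoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that sparse matrices with an $n\times n$ product can be multiplied polynomially faster than by the algorithm of Yuster and Zwick (ACM TALG'05), whenever the exponent of that algorithm exceeds $9/4$. Through the reductions of Graf, Labib and Uzna\'nski, the speedup extends to all pairs Hamming distances, dominance products, threshold products and $\ell_{2p+1}$ distances. For $n$ vectors of dimension $n$ the running time is $\bigo(n^{2.5885})$. The gain over the previous exponent $(13-\sqrt7)/4=2.58856\ldots$ is small. However, by the recently announced lower bounds for dense matrix multiplication, that exponent is the limit of the method of Matou\v{s}ek (IPL'91) and Yuster (SODA'09). For vectors of large dimension $d$ we obtain time $\bigo(dn^{3/2-\eps}+\poly(n))$, which that method would not reach even with dense multiplication in linear time.

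We also compute the Hamming distances between a pattern of length $m$ and a text of length $n$ in time $\bigo(nm^{\sqrt2-1+\eps}+\poly(m))$. For long texts this lowers the exponent of Abrahamson (SICOMP'87) from $1/2$ to less than $0.4143$. All our algorithms are deterministic and exact, and all rest on one decomposition of the identity matrix.
\end{abstract}

\section{Introduction}

For a score function $\diamond$, the $(+,\diamond)$ product of two vectors is $\sum_k x_k\diamond y_k$. An \textsc{AllPairs} problem asks for this product between all pairs from two lists of $n$ vectors of dimension $d$. A pattern matching problem asks for it between a pattern of length $m$ and every window of a text of length $n$. Graf, Labib and Uzna\'nski~\cite{GLU17} proved that in both settings Hamming distance, dominance, threshold, $\ell_1$ distance and many other scores are equivalent up to polylogarithmic factors. They also proved the \textsc{AllPairs} versions equivalent to multiplying two sparse matrices with $nd$ nonzero entries and an $n\times n$ product.

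The fastest known algorithms for these problems follow one plan. Matches of rare (\emph{light}) symbols are enumerated one by one, and frequent (\emph{heavy}) symbols go to a dense matrix product or to the FFT. For pattern matching this gives $\softo(n\sqrt m)$. For all pairs with $d=n$ it gives the exponent $(13-\sqrt7)/4$. The equivalences of~\cite{GLU17} show that this tradeoff is a single obstacle, common to the whole class, and leave open whether any algorithm gets past it. The question has become sharper now that the exponents of dense matrix multiplication are reported to be known exactly~\cite{Ope26b,Vas26}, since no further progress can come from that side.

\subsection*{Our contribution:}
We show that the heavy/light tradeoff is not optimal. Table~\ref{tab:results} lists the new bounds.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
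\toprule
Problem & Range & Previous bound & This paper\\
\midrule
All pairs Hamming, & $d=n$ & $n^{2.58856\ldots+o(1)}$ & $\bigo(n^{2.5885})$\\
\quad dominance, threshold, $\ell_{2p+1}$ & $d=n^\delta$, $\delta>5/8$ & $n^{\rho(1+\delta)+o(1)}$ & $\bigo(n^{\rho(1+\delta)-\eps})$\\
 & $d\ge n^C$ & at least $dn^{3/2}$ & $\bigo(dn^{3/2-\eps})$\\
Pattern matching, same scores & $n\ge m^C$ & $\softo(nm^{1/2})$ & $\softo(nm^{0.4143})$\\
Pattern matching, any score, $m$ symbols & $n\ge m^C$ & $\bigo(nm)$ & $\bigo(nm^{0.6181})$\\
\bottomrule
\end{tabular}
\caption{Old and new running times. Here $C$ and $\eps$ are suitable positive constants, and $\rho$ is the Yuster--Zwick exponent, defined in~\eqref{eq:rho}.}
\label{tab:results}
\end{table}

The main step is a reduction for sparse matrix multiplication (Theorem~\ref{th:reduction}). It enumerates polynomially fewer pairs of nonzero entries than the naive algorithm does, and recovers the rest from a few dense products. In these products the inner dimension is smaller than the original one by a factor $K$, while the product of the two outer dimensions is larger by only slightly more than $K$. If the inner dimension is the longest of the three, this exchange makes the dense product cheaper. Both sides of the tradeoff thus improve at once.

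The results have limits. For $d=n$ we stay above $n^{2.5}$, for $d\le n^{5/8}$ we gain nothing, and the pattern matching bounds need a text polynomially longer than the pattern. The constants are far from practical.

\subsection*{Further applications:}
\begin{itemize}
\item The closest pair under $\ell_\infty$ reduces to threshold products by binary search~\cite{ILLP04}. For $n$ points in $n$ dimensions with polynomially bounded integer coordinates it can therefore be found in time $\softo(n^{2.5885})$.
\item Matrix rigidity is far from additive under direct sums. For \emph{every} matrix $Z$, a block diagonal matrix made of polynomially many copies of $Z$ is not rigid (Corollary~\ref{cor:rigid}).
\end{itemize}

\section{Related work}

\textbf{All pairs problems.} Matou\v{s}ek~\cite{Mat91} computed dominance products for $d=n$ in time $\bigo(n^{(3+\omega)/2})$, where $\omega$ is the exponent of matrix multiplication. The same bound was obtained for $\ell_1$ distances in~\cite{ILLP04} and for Hamming distances in~\cite{MKZ09}. Yuster~\cite{Yus09} merged the dense work into one rectangular product, and Gold and Sharir~\cite{GS17} analyzed other dimensions. To our knowledge, all later gains in the exponent came from faster dense multiplication. The current value $(13-\sqrt7)/4$ is due to Uzna\'nski~\cite{Uzn26}. The lack of conditional lower bounds for these problems is discussed in~\cite{Fis26,SVX26}.

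\textbf{Sparse matrix multiplication.} The heavy/light algorithm is due to Yuster and Zwick~\cite{YZ05}; see~\cite{KSV06} for rectangular matrices. Later work, such as~\cite{ABFK24}, also exploits sparsity of the output. Our outputs may be dense.

\textbf{Dense matrix multiplication.} OpenAI~\cite{Ope26a} proved $\omega\le9/4$. Uzna\'nski~\cite{Uzn26} and Amanov, van den Berg and Zuiddam~\cite{ABZ26} extended the bound to rectangular products. Matching lower bounds were announced in~\cite{Ope26b,Vas26}. Our proofs use only the upper bounds, as a black box.

\textbf{Pattern matching.} An alphabet of size $\sigma$ can be handled in time $\softo(n\sigma)$~\cite{FP74}, even for an arbitrary score~\cite{LP11}. Abrahamson~\cite{Abr87} obtained $\bigo(n\sqrt{m\log m})$ for Hamming distances. Chan, Jin, Vassilevska Williams and Xu~\cite{CJVX23} removed the logarithmic factor using randomization.

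\textbf{Techniques.} The closest work is the refutation of the 3SUM and APSP hypotheses by Alman and Vassilevska Williams~\cite{AV26}; see also~\cite{KL26,CIMY26}. They compute selected entries of a thin matrix product from a small pool of shared values and a few private products per entry. We take this principle from them, and Lemma~\ref{lem:scheme} is a statement of the same type. Sums of shared products along the lines of a grid appear in the version of Karingula and Lovett~\cite{KL26}. In the thin product problem one of the three matrices is sparse. We have to beat an enumeration that already profits from the sparsity of \emph{both} factors, and the resulting dense products must be cheaper than an optimal one. Our construction uses a set system in the style of Nisan and Wigderson~\cite{NW94}, and combines levels in the manner of Smolyak's sparse grids~\cite{Smo63}.

\section{Preliminaries}

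We write $[n]=\{0,\dots,n-1\}$, and $\mm{n_1,n_2,n_3}$ for the product of an $n_1\times n_2$ matrix by an $n_2\times n_3$ matrix. Its \emph{rank} is the least number of multiplications in a bilinear algorithm for it. Define the symmetric function
\[
W(a_1,a_2,a_3)=\frac{(a_1a_2+a_2a_3+a_3a_1)^2}{4a_1a_2a_3}.
\]
In particular $W(2,1,2)=4$ and $W(1,k,1)=k+1+\frac1{4k}$.

\begin{theorem}[{\cite[Theorem 1.2]{ABZ26}, following \cite{Ope26a,Uzn26}}]
\label{th:mm}
For all $a_1,a_2,a_3,\delta>0$, the rank of $\mm{\lceil n^{a_1}\rceil,\lceil n^{a_2}\rceil,\lceil n^{a_3}\rceil}$ over $\mathbb Q$ is $\bigo(n^{W(a_1,a_2,a_3)+\delta})$.
\end{theorem}

For very thin products the cited theorem gives the sum of the two largest $a_i$, which is at most $W$ by the AM--GM inequality. As usual, we take tensor powers of a fixed identity. Then the bilinear algorithm can be written down in polynomial time, and the bound also holds for the total number of operations. By padding, finitely many identities serve any compact set of positive exponents. Cutting a long dimension into pieces of length $N^k$ for a large constant $k$ shows that, for every $\delta>0$,
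\begin{equation}
\label{eq:long}
\mm{N,G,N}\text{ and }\mm{N,N,G}\text{ take time }\bigo(GN^{1+\delta}+\poly(N)).
\end{equation}

Let $\sparse(n,M)$ be the problem of computing $AB$, where $A$ has $n$ rows, $B$ has $n$ columns, and each has at most $M$ nonzero entries. These entries are listed by column of $A$ and by row of $B$. The \emph{weight} of an inner index is the larger of the numbers of nonzero entries in its column of $A$ and in its row of $B$. The weights sum to at most $2M$.

Let $M=n^\mu$ with $\mu\ge5/4$. The Yuster--Zwick algorithm multiplies the $n^k$ heaviest indices densely and spends $\bigo(n^{2\mu-k})$ time on the others. Balancing the two costs gives the exponent
\begin{equation}
\label{eq:rho}
\rho(\mu)=W(1,k,1)=2\mu-k,\qquad\text{where $k\ge\tfrac12$ solves }\ \mu=k+\frac12+\frac1{8k}.
\end{equation}
We have $\rho(\mu)>\mu+1/2$ and $\rho(2)=(13-\sqrt7)/4$. The conditions $k>1$, $\mu>13/8$ and $\rho(\mu)>9/4$ are equivalent.

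A \emph{piecewise polynomial} is a fixed finite sum of polynomials in $x,y$, each multiplied by the indicator of a halfplane. Examples are the scores of Hamming distance, dominance, threshold and $\ell_{2p+1}$ distance, and also $\max$.

\begin{theorem}[{\cite[Theorems 6.1 and 7.3]{GLU17}}]
\label{th:glu}
Let $\diamond$ be a piecewise polynomial, with inputs and coefficients bounded by $\poly(n)$. Its all pairs problem and its pattern matching problem each reduce to $\poly\log n$ instances of the same size for Hamming distance and for ordinary multiplication. All pairs Hamming distances reduce to $\sparse(n,nd)$ in time $\softo(nd+n^2)$.
\end{theorem}

\section{Main results}

\emph{Remark:} We work on a word RAM with logarithmic word size. Entries of matrices and vectors are integers of absolute value $\poly(n)$.

\begin{theorem}
\label{th:main}
For every $\mu>13/8$ there is $\eps>0$ such that $\sparse(n,n^\mu)$ can be solved deterministically in time $\bigo(n^{\rho(\mu)-\eps})$. For $\mu=2$ the time is $\bigo(n^{2.588496})$.
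\end{theorem}

\begin{theorem}
\label{th:long}
There is $\eps>0$ such that $\sparse(n,M)$ can be solved deterministically in time $\bigo(Mn^{1/2-\eps}+\poly(n))$, for all $M$.
\end{theorem}

An ordinary product $\mm{n,d,n}$ is itself an instance of $\sparse(n,nd)$, so Theorem~\ref{th:glu} gives the following.

\begin{corollary}
For every piecewise polynomial $\diamond$, the $(+,\diamond)$ products of all pairs among $n$ vectors of dimension $d$ can be computed in time
\begin{itemize}
\item $\bigo(n^{2.5885})$ if $d=n$;
\item $\bigo(n^{\rho(1+\delta)-\eps})$ if $d=n^\delta$ with $\delta>5/8$, where $\eps>0$ depends on $\delta$;
\item $\bigo(dn^{3/2-\eps}+\poly(n))$ for all $d$, where $\eps>0$ is an absolute constant.
\end{itemize}
\end{corollary}

For pattern matching we need no structure in the score at all.

\begin{theorem}
\label{th:pm}
Fix $0<\tau<1$ and $\eps>0$. Let $\diamond$ be any score, given as a table of integers of absolute value $\poly(m)$, on an alphabet of size $\sigma=\bigo(m^{\tau+\tau^2})$. For a pattern $\mathbf P$ of length $m$ and a text $\mathbf T$ of length $n$, all values $\mathbf O[i]=\sum_j\mathbf P[j]\diamond\mathbf T[i+j]$ can be computed deterministically in time $\bigo(nm^{\tau+\eps}+\poly(m))$.
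\end{theorem}

\begin{corollary}
\label{cor:pm}
For every $\eps>0$, pattern matching under Hamming distance over any integer alphabet takes time $\bigo(nm^{\sqrt2-1+\eps}+\poly(m))$. The same holds for every piecewise polynomial, up to a $\poly\log n$ factor.
\end{corollary}

The degree of $\poly(m)$ depends on the fixed constants. We prove Theorem~\ref{th:main} in Section~\ref{sec:smm} and the remaining statements in Section~\ref{sec:long}.

All algorithms are described over a prime field $\mathbb F_p$, with $2n<p<4n$ for matrices and $2m<p<4m$ for pattern matching. We may assume that $n$ and $m$ exceed any constant, so the finitely many rational identities taken from Theorem~\ref{th:mm} hold modulo $p$. The outputs are polynomially bounded, and Chinese remaindering recovers them from constantly many such primes. If $M$ is superpolynomial in Theorem~\ref{th:long}, we first cut the inner dimension into pieces of a suitable polynomial size, and add the integer results.

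\section{Warm-up}

Suppose that a bilinear algorithm with $R$ multiplications is run on $b$ inputs. The pair $(\ell,u)\in[b]\times[R]$ names the $u$-th linear form of the $\ell$-th input, and we call $u$ its \emph{color}. A single nonzero input entry may affect all $R$ colors. This is how fast algorithms destroy sparsity.

Throughout, $Q\ge2$ is a constant integer, $R=2^L$ with $L\ge 1$, and
\[
\eta=\log_2(1+1/Q),
\]
which tends to $0$ as $Q$ grows.

\paragraph*{Superposition:}
Group the pairs into classes of size $q$, and write each value as the sum over its class minus the values of the other members. There are few class sums. We choose the classes so that the corrections caused by one input fall on only about $q$ colors in total.

\begin{lemma}
\label{lem:classes}
Let $q\ge1$ and let $b$ be a multiple of $qR^{Q-1}$. There is a partition of $[b]\times[R]$ into classes of size $q$, and there are sets $\Gamma(\ell)\subseteq[R]$ of size at most $4qR^\eta$, such that $u'\in\Gamma(\ell)$ whenever $(\ell,u)$ and $(\ell',u')$ are distinct members of one class. These objects can be built in time $\softo(q^2Q^L+qbR)$.
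\end{lemma}

\begin{proof}
By taking disjoint copies, we may assume $b=qR^{Q-1}$. For words $v,v'\in[Q]^L$ let $\mathrm{agr}(v,v')$ be the number of positions where they agree. For fixed $v'$, the average of $2^{\mathrm{agr}(v,v')}$ over all $v$ is $(1+1/Q)^L=R^\eta$. Choose words $v_1,\dots,v_{2q}$ in turn, allowing repetitions, so that each $v_j$ minimizes $\sum_{j'<j}2^{\mathrm{agr}(v_j,v_{j'})}$. The sum over all ordered pairs $j\ne j'$ is then less than $4q^2R^\eta$. By Markov's inequality we can keep $q$ indices $j$, each satisfying
\[
\sum_{j'\ne j}2^{\mathrm{agr}(v_j,v_{j'})}\le4qR^\eta.
\]

A \emph{point} is an $L\times Q$ array of bits. For a kept index $j$, let $\pi_j$ read the $L$ bits in positions $(i,v_j[i])$ of a point, and interpret them as an element of $[R]$. A \emph{$j$-line} is a maximal set of points that agree outside these positions. There are $R^{Q-1}$ such lines, and $\pi_j$ maps each of them bijectively onto $[R]$.

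Identify $[b]$ with the set of all lines, each labeled by its index $j$. If $\ell$ is a $j$-line, map $(\ell,u)$ to the point of $\ell$ where $\pi_j=u$. Every point has exactly one preimage for each $j$, and these sets of $q$ preimages are our classes. For a $j$-line $\ell$ put $\Gamma(\ell)=\bigcup_{j'\ne j}\pi_{j'}(\ell)$. This set contains the colors of all other members of the class of $(\ell,u)$. Its size is as claimed because $|\pi_{j'}(\ell)|=2^{\mathrm{agr}(v_j,v_{j'})}$. Exhaustive search for the words and enumeration of the classes give the time bound.
\end{proof}

\paragraph*{Levels:}
One partition splits the identity into a part of low rank and a part that touches few colors. Subtracting two such splittings gives a matrix with \emph{both} properties. We can then decide separately for each term of a product which property to use.

\begin{lemma}
\label{lem:levels}
Let $b$ be a multiple of $2^tR^{Q-1}$. The identity matrix indexed by $[b]\times[R]$ is a sum $\Delta_0+\dots+\Delta_t$ of integer matrices with the following properties.
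\begin{enumerate}
\item[(a)] $\Delta_i=F_iE_i$, where $E_i$ has at most $2bR/2^i$ rows. Each column of $E_i$ and each row of $F_i$ has at most two nonzero entries.
\item[(b)] For $i<t$ there are sets $\Gamma_i(\ell)$ of at most $12\cdot2^iR^\eta$ colors, such that $\Delta_i[(\ell',u'),(\ell,u)]\ne0$ implies $u'\in\Gamma_i(\ell)$.
\item[(c)] Each row of $\Delta_i$ has at most $3\cdot2^i$ nonzero entries.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:classes} with $q=2^i$, and let $J_i$ be the $0/1$ matrix of the relation ``lie in one class''. Then $J_0=I$. Put $\Delta_i=J_i-J_{i+1}$ for $i<t$, and $\Delta_t=J_t$. The sum telescopes to $I$, and (c) is immediate.

We have $J_i=P_iP_i^T$, where $P_i$ is the incidence matrix of pairs and classes. It has $bR/2^i$ columns and one nonzero entry in each row. So (a) holds with $F_i=[P_i\ \ {-P_{i+1}}]$ and $E_i=[P_i\ \ P_{i+1}]^T$, where the second block is omitted for $i=t$.

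For $i<t$ the diagonal of $\Delta_i$ is zero. Hence a nonzero entry joins two distinct members of a class in one of the two partitions. The union of the two sets $\Gamma(\ell)$ gives (b).
\end{proof}

\section{Sparse matrix multiplication}
\label{sec:smm}

We now prove Theorem~\ref{th:main}. The following reduction treats the inner indices whose weight is near the heavy/light threshold. On $D$ indices of weight $s$, the two classical options are $Ds^2$ operations or one product $\mm{n,D,n}$.

\begin{theorem}
\label{th:reduction}
Fix an integer $Q\ge15$ and positive reals $\theta,\gamma,\lambda$ with $\theta<\frac1{4Q}$ and $\gamma+8\eta<\lambda<1$. Let $A$ be $n\times D$ and $B$ be $D\times n$, with all weights at most $s$, where $s\ge1$. Then $AB$ can be computed in time
\[
\bigo\big(Ds^2n^{-\gamma\theta}+(Ds+n^2)\,n^{1/4}\big)
\]
plus the time for $\bigo(\log^2n)$ products of the form
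\[
\mm{\bigo(n^{a_1}),\ \lceil D/n^\theta\rceil,\ \bigo(n^{a_3})},\qquad a_1,a_3\le1+\theta,\quad a_1+a_3=2+(1+\lambda)\theta.
\]
The factors of these products are produced as lists of $\bigo(Ds\,n^{1/4})$ nonzero entries.
\end{theorem}

\begin{proof}
\emph{Parameters.} Put $K=\lceil n^\theta\rceil$, $h=K^2$ and $g=K^{1-\lambda}$. Fix $0<\beta\le1/2$ so small that
\begin{equation}
\label{eq:beta}
(4+\beta)Q\theta<1\qquad\text{and}\qquad(4+\beta)(1+2\eta)-4<\lambda-\gamma.
\end{equation}
Let $R$ be the largest power of two not exceeding $K^{4+\beta}$. Since $W(2,1,2)=4$, the rank of $\mm{h,K,h}$ is at most $R$. Thus we have $R\times hK$ matrices $U,V$ and $h\times h$ matrices $C_u$, such that for every $h\times K$ matrix $A'$ and every $K\times h$ matrix $B'$,
\[
A'B'=\sum_{u\in[R]}(U\,\mathrm{vec}A')_u\,(V\,\mathrm{vec}B')_u\,C_u.
\]
Here $\mathrm{vec}$ lists the entries of a matrix as a vector. Define
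\[
g_i=\max\Big(1,\ \frac{2^ihK}{2R}\Big),
\]
and let $t$ be the least index with $g_t\ge g$. Then $2^t<4gR/(hK)\le R$. Also $2^tR^{Q-1}h\le4R^Q=o(n)$ by~\eqref{eq:beta}. After adding $o(n)$ zero rows to $A$ and zero columns to $B$, we may assume that $n=bh$ with $b$ a multiple of $2^tR^{Q-1}$. We also pad the inner dimension to a multiple of $K$.

\emph{Reformulation.} Cut $A$ into $h\times K$ blocks $A_{\ell,\kappa}$ and $B$ into $K\times h$ blocks $B_{\kappa,\ell}$, where $\ell\in[b]$ and $\kappa$ takes $\lceil D/K\rceil$ values. Let $X$ be the matrix with $nK$ rows whose column $\kappa$ stacks the vectors $\mathrm{vec}A_{\ell,\kappa}$ over all $\ell$. Define $Y$ in the same way from the blocks $B_{\kappa,\ell}$. For a row $e$ of $X$ or $Y$, let $\ell(e)$ be the block it comes from. Put $\hat U=I_b\otimes U$, $\hat V=I_b\otimes V$ and $G=\hat UXY^T\hat V^T$. Block $(\ell,\ell')$ of $AB$ equals
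\begin{equation}
\label{eq:decode}
\sum_{u\in[R]}G[(\ell,u),(\ell',u)]\,C_u.
\end{equation}
So we need only the $b^2R$ entries of $G$ whose row and column have the same color. We call these entries \emph{monochromatic}.

Take the matrices $\Delta_i$ of Lemma~\ref{lem:levels}. For a shift $\xi\in[R]$, chosen below, obtain $\Delta'_j$ from $\Delta_j$ by renaming each color $u$ as $u+\xi\bmod R$. The matrices $\Delta'_j$ also satisfy the lemma, with the sets $\Gamma_j(\ell)+\xi$. Therefore
\[
G=\sum_{0\le i,j\le t}G_{ij},\qquad G_{ij}=(\Delta_i\hat U)\,XY^T\,(\Delta'_j\hat V)^T.
\]
By (c), each row of $\Delta_i\hat U$ and of $\Delta'_j\hat V$ has at most $3\cdot2^thK\le12KR$ nonzero entries. We compute the monochromatic entries of each $G_{ij}$ in one of two ways.

\emph{Pairs with $g_ig_j\ge g$.} We factor $\Delta_i\hat U=\Phi\Psi$ so that $\Psi$ has at most $nK/g_i$ rows. If $g_i=1$, take $\Phi=\Delta_i\hat U$ and $\Psi=I$. Otherwise take $\Phi=F_i$ and $\Psi=E_i\hat U$, which has at most $2bR/2^i=nK/g_i$ rows. In both cases $\Phi$ has $\bigo(KR)$ nonzero entries per row, and $\Psi$ has at most $2R$ per column. Factor $\Delta'_j\hat V=\Phi'\Psi'$ in the same way, and compute
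\[
(\Psi X)(\Psi'Y)^T.
\]
Each monochromatic entry of $G_{ij}$ is a known linear combination of $\bigo(K^2R^2)$ entries of this product. Each factor has $\bigo(DsR)$ nonzero entries. Choose reals $1\le g'\le g_i$ and $1\le g''\le g_j$ with $g'g''=g$. The outer dimensions are at most $nK/g'$ and $nK/g''$, so after padding the product has the stated form.

\emph{Pairs with $g_ig_j<g$.} Here $i,j<t$, so (b) applies. A monochromatic entry of color $u$ is a known linear combination of $\bigo(K^2R^2)$ entries $(XY^T)[e,f]$, all of which satisfy
\begin{equation}
\label{eq:share}
u\in\Gamma_i(\ell(e))\qquad\text{and}\qquad u\in\Gamma_j(\ell(f))+\xi.
\end{equation}
We find these entries by enumeration, keeping a separate $nK\times nK$ array of counters for each $u$. For each column $\kappa$ and color $u$, list the nonzero entries $X[e,\kappa]$ that satisfy the first condition and the nonzero entries $Y[f,\kappa]$ that satisfy the second. For every pair from the two lists, add its product to counter $(e,f)$.

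To count these pairs, fix nonzero entries $X[e,\kappa]$ and $Y[f,\kappa]$. There are at most $Ds\cdot Ks$ such choices. For a uniformly random $\xi$, the expected number of colors satisfying~\eqref{eq:share} is
\[
\frac{|\Gamma_i(\ell(e))|\cdot|\Gamma_j(\ell(f))|}{R}\le144\cdot2^{i+j}R^{2\eta-1}.
\]
The definition of $g_i$ gives $2^{i+j}\le4g_ig_jR^2/(hK)^2<4gR^2/(hK)^2$. Hence the expected number of enumerated pairs is
\[
\bigo\Big(Ds^2\cdot\frac gK\cdot\frac{R^{1+2\eta}}{h^2}\Big)=\bigo\big(Ds^2K^{-\lambda+(4+\beta)(1+2\eta)-4}\big).
\]
By the strict inequality in~\eqref{eq:beta}, the sum over all $(i,j)$ of this kind is $\bigo(Ds^2K^{-\gamma})$. Changing $\xi$ only rotates the lists on the side of $Y$. So the exact totals for all $\xi$ follow from the lengths of the lists, in time $\bigo(R^2)$ per column $\kappa$ and pair $(i,j)$. We compute these totals first and fix the best shift.

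\emph{Remaining work.} For one pair $(i,j)$, forming the factors or the lists and comparing the shifts takes time $\bigo(DsR^2)$. Clearing the counters and evaluating the $b^2R$ linear combinations takes time $\bigo(n^2R^3)$. Evaluating~\eqref{eq:decode} takes time $\bigo(n^2R)$. Building $U$, $V$, the $C_u$ and the partitions is cheaper, since $4^tQ^L\le R^{2+\log_2Q}\le R^Q\le n$. There are $\bigo(\log^2R)$ pairs, and $R^3\log^2R=\bigo(K^{14})=\bigo(n^{1/4})$ because $\theta<1/60$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M=n^\mu$ and let $k>1$ be as in~\eqref{eq:rho}. We will choose parameters for Theorem~\ref{th:reduction} and thresholds $1<k_1<k<k_2$. Split the inner indices into $\bigo(\log n)$ groups, where group $s$, for a power of two $s$, holds the weights in $(s/2,s]$. This group has $D\le4M/s$ indices. Write $M/s=n^x$.

If $x\ge k_2$, use the naive algorithm, in time $\bigo(Ms+n^2)$. If $x\le k_1$, use one dense product. Otherwise apply Theorem~\ref{th:reduction} and compute its products densely. Their inner dimension is $\bigo(n^{a_2})$ with $a_2=k_2-\theta$. For fixed $a_2$ and $a_1+a_3$, the value
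\[
W(a_1,a_2,a_3)=\frac{(a_2(a_1+a_3)+a_1a_3)^2}{4a_2\cdot a_1a_3}
\]
decreases in $a_1a_3$ as long as $a_1a_3\le a_2(a_1+a_3)$. This holds here, as $a_2>0.9$ and $a_1,a_3<1.1$. So the worst case is the most unbalanced one, $\{a_1,a_3\}=\{1+\theta,1+\lambda\theta\}$. By Theorem~\ref{th:mm}, the algorithm achieves every exponent larger than the maximum of
\begin{equation}
\label{eq:five}
\begin{gathered}
2\mu-k_2,\qquad W(1,k_1,1),\qquad 2\mu-k_1-\gamma\theta,\\
W(1+\theta,\ k_2-\theta,\ 1+\lambda\theta),\qquad\max(\mu,2)+\tfrac14.
\end{gathered}
\end{equation}

The first, second and fifth quantities are less than $\rho(\mu)$. For the other two, choose $0<\lambda<1-1/k$, put $\gamma=\lambda/2$, and take $Q\ge15$ with $8\eta<\lambda/2$. The partial derivatives of $W$ at $(1,k,1)$ are $\frac12+\frac1{4k}$ in each outer argument and $1-\frac1{4k^2}$ in the middle one. Hence
\[
\frac{d}{d\theta}W(1+\theta,\ k-\theta,\ 1+\lambda\theta)\Big|_{\theta=0}=\Big(\frac12+\frac1{4k}\Big)\Big(\lambda-1+\frac1k\Big)<0.
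\]
Fix $0<\theta<1/(4Q)$ with $W(1+\theta,k-\theta,1+\lambda\theta)<\rho(\mu)$. If $k_1$ and $k_2$ are close enough to $k$, the third and fourth quantities are also less than $\rho(\mu)$.

For $\mu=2$ we have $k=(3+\sqrt7)/4=1.411437\ldots$, and we take
\[
Q=80,\quad\theta=0.003,\quad\gamma=0.05,\quad\lambda=0.2,\quad k_1=1.41136,\quad k_2=1.41151.
\]
These values are admissible, as $8\log_2(81/80)<0.144$ and $0.003<1/320$. The first and third quantities in~\eqref{eq:five} equal $2.58849$, and the fifth equals $2.25$. The second and fourth are
\[
W(1,\,1.41136,\,1)<2.588495,\qquad W(1.003,\,1.40851,\,1.0006)<2.58845.\qedhere
\]
\end{proof}

\section{Long texts and long vectors}
\label{sec:long}

On a long input, \eqref{eq:long} lets us apply any fixed linear map to all blocks of the input in almost linear time. It then suffices to have a short description of the bilinear forms that we want to evaluate.

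\begin{definition}
Let $(T_e)$ be a family of bilinear forms in vectors $y$ and $z$. A \emph{scheme of size $N$ and cost $c$} for it consists of bilinear forms $H_i(y,z)$ and linear forms $\psi_i(z)$, at most $N$ in total, together with an expression of each $T_e$ as a sum of at most $c$ terms. Each term is either a scalar multiple of some $H_i(y,z)$, or a product $\varphi(y)\psi_i(z)$ with an arbitrary linear form $\varphi$.
\end{definition}

\begin{lemma}
\label{lem:evaluate}
Fix $\delta>0$. Suppose that a scheme of size $N$ and cost $c$ is given by a description of length $\poly(N)$, and that $z$ has at most $N$ coordinates. Let $x^1,\dots,x^G$ be vectors with $M$ nonzero entries in total. In time $\bigo(Mc+GN^{1+\delta}+\poly(N))$ we can compute
\begin{enumerate}
\item[(i)] given $y$, the $G$ linear forms $\sum_ex^j_e\,T_e(y,\cdot)$;
\item[(ii)] given $z^1,\dots,z^G$, the linear form $\sum_j\sum_ex^j_e\,T_e(\cdot,z^j)$.
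\end{enumerate}
\end{lemma}

\begin{proof}
(i) In time $\poly(N)$, evaluate every $\varphi$ at $y$ and form the matrix whose columns are the linear forms $H_i(y,\cdot)$ and $\psi_i$. Each $T_e(y,\cdot)$ is a known combination of at most $c$ columns. For each $j$, add up the multipliers of the columns, in total time $\bigo(Mc+GN)$. One product $\mm{N,N,G}$ gives the result.

(ii) One product $\mm{N,N,G}$ gives all values $\psi_i(z^j)$. For each term $\varphi\psi_i$ of each $T_e$, accumulate $\sum_jx_e^j\psi_i(z^j)$ in a counter. For the other terms, accumulate the multiplier $\alpha_{ji}$ of $H_i$ in $\sum_ex_e^jT_e$. These two steps take time $\bigo(Mc+GN+\poly(N))$. Now
\[
\sum_j\alpha_{ji}H_i(\cdot,z^j)=H_i\Big(\cdot,\sum_j\alpha_{ji}z^j\Big),
\]
and one product $\mm{N,G,N}$ gives all the inner sums. Assembling the answer takes time $\poly(N)$. In both parts, the products are bounded by~\eqref{eq:long}.
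\end{proof}

A family $S$ has \emph{rank at most $R$} if $S_e=\sum_{u\in[R]}U[u,e]\,v_u(y)w_u(z)$ for some matrix $U$ and linear forms $v_u,w_u$. Let $S^{\otimes r}$ be the family of all tensor products of $r$ members of $S$. Let $S^{\otimes r}(\sigma,B)$ consist of these forms on all pairs $(y^{(\alpha)},z^{(\ell)})$, where $\alpha\in[\sigma]$ and $\ell\in[B]$ index separate copies of the variables.

\begin{lemma}
\label{lem:scheme}
Fix integers $r\ge r'\ge1$ and $Q\ge2$. Let $S$ be a family of $f\le R$ forms in $\poly(R)$ variables, given with a decomposition of rank at most $R=2^L$. Let $q=2^t\le\poly(R)$, $B=(qR^{Q-1})^r$ and $w=q^{r/r'}R^{\eta r}$. In time $\poly(R,\sigma)$ we can build a scheme for $S^{\otimes r}(\sigma,B)$ of
\[
\text{size }\ \softo\Big(Bf^r\Big(\frac{\sigma(R/f)^{r'}}q+w\Big)\Big)\qquad\text{and cost }\ \softo(R^{r'}+w),
\]
where $\softo$ hides a power of $\log R$.
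\end{lemma}

\begin{proof}
Let $b=qR^{Q-1}$, and let $P$ be the family of the $bf$ forms $S_e(y,z^{(\ell)})$ with $\ell\in[b]$. The columns of $\hat U=I_b\otimes U$ express these forms in terms of the products $v_u(y)w_u(z^{(\ell)})$. Define $P^i$ by using $\Delta_i\hat U$ in place of $\hat U$. Then $P_e=\sum_{i=0}^tP_e^i$ for each of the $bf$ indices $e$. Lemma~\ref{lem:levels} gives two descriptions of $P^i_e$.
\begin{itemize}
\item By (a), it is a combination of at most $2R$ forms from a pool of at most $2bR/2^i$ bilinear forms, one for each column of $F_i$. The pool does not depend on $e$.
\item By (b), if $i<t$, it is a sum of at most $12\cdot2^iR^\eta$ terms $v_u(y)\psi_{e,u}(z)$, one for each color that occurs.
\end{itemize}

First let $\sigma=1$, so that our family is $P^{\otimes r}$. Expand each of its $Bf^r$ members into the $(t+1)^r$ summands $P^{i_1}_{e_1}\otimes\dots\otimes P^{i_r}_{e_r}$, and fix $(i_1,\dots,i_r)$.

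Suppose that the $r'$ largest levels sum to at least $t$. Use the first description in these $r'$ factors, and leave the other factors as they are. The summand becomes a combination of at most $(2R)^{r'}$ bilinear forms. As $e_1,\dots,e_r$ vary, the number of forms used is at most
\[
(2bR)^{r'}2^{-t}(bf)^{r-r'}=\bigo\big(Bf^r(R/f)^{r'}/q\big).
\]

Otherwise all levels are below $t$, and their sum is below $tr/r'$. Use the second description in all factors. The summand becomes a sum of $\bigo(w)$ terms $\varphi(y)\psi(z)$. As $e_1,\dots,e_r$ vary, this uses $\bigo(Bf^rw)$ linear forms $\psi$.

For general $\sigma$, repeat the bilinear forms for each copy of $y$. The linear forms in $z$ are shared by all copies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pm}]
Increasing $\tau$ slightly, we may assume that $\tau=r'/r$ is rational. Choose $Q$ with $\eta\le\eps/3$, and put $a=\lceil m^{1/r}\rceil$. Let $S$ consist of the $f=a$ forms $S_e=\sum_{j\in[a]}y_jz_{e+j}$ with $e\in[a]$. This family describes polynomial multiplication, so its rank is at most $2a-1$ by evaluation and interpolation. Take powers of two $R\in[2a,4a)$ and $q=\Theta(m^{\tau^2})$. Then
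\[
\sigma(R/f)^{r'}/q=\bigo(m^\tau),\qquad R^{r'}=\bigo(m^\tau),\qquad w=\bigo(m^{\tau+\eta}).
\]
Lemma~\ref{lem:scheme} gives a scheme for $S^{\otimes r}(\sigma,B)$ of cost $\bigo(m^{\tau+\eps/2})$ and size $N=\Theta(Ba^rm^{\tau+\eps/2})$, where $B=\poly(m)$. There are $B(2a-1)^r\le N$ variables $z$.

The forms of this family are $\sum_{\mathbf j\in[a]^r}y^{(\alpha)}_{\mathbf j}z^{(\ell)}_{\mathbf e+\mathbf j}$ with $\mathbf e\in[a]^r$. Put $\val(\mathbf e)=\sum_{i\in[r]}e_ia^i$, which is additive in $\mathbf e$. For each symbol $\alpha$ set
\[
y^{(\alpha)}_{\mathbf j}=\mathbf P[m-1-\val(\mathbf j)]\diamond\alpha
\]
if $\val(\mathbf j)<m$, and $y^{(\alpha)}_{\mathbf j}=0$ otherwise. Cut the text into blocks of length $a^r$, and arrange them into $G=\lceil n/(Ba^r)\rceil$ groups of at most $B$ blocks. The vector $x$ of a group has a $1$ at $(\alpha,\ell,\mathbf e)$ if its $\ell$-th block has symbol $\alpha$ at offset $\val(\mathbf e)$, and zeros elsewhere. These vectors have $n$ nonzero entries in total.

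Apply Lemma~\ref{lem:evaluate}(i), with $\delta$ so small that $N^\delta\le m^{\eps/2}$. This takes time $\bigo(nm^{\tau+\eps}+\poly(m))$. If block $\ell$ starts at position $i_0$, add the coefficient of $z^{(\ell)}_{\mathbf u}$ to $\mathbf O[i_0+\val(\mathbf u)-(m-1)]$, ignoring positions out of range. In this way each score $\mathbf P[j]\diamond\mathbf T[i]$ is added exactly once to $\mathbf O[i-j]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pm}]
Let $\tau=\sqrt2-1$, so that $1-\tau=\tau+\tau^2$. We count matches. Sort the pattern and look up each text symbol by binary search. Symbols that occur at most $m^\tau$ times in the pattern give at most $nm^\tau$ matches, which we enumerate. At most $m^{\tau+\tau^2}$ symbols remain. Replace all other symbols by one symbol that always scores zero, and apply Theorem~\ref{th:pm}. Theorem~\ref{th:glu} extends the bound to piecewise polynomials.
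\end{proof}

We turn to Theorem~\ref{th:long}. Below $Mn^{1/2}$, we can no longer afford to write the larger factor of a product from Theorem~\ref{th:reduction} in dense form. The next lemma avoids doing so.

\begin{lemma}
\label{lem:onesided}
For every $0<\beta<1$ there is $\eps'>0$ with the following property. A matrix with $D$ columns and at most $\nu^{1-\beta}$ rows can be multiplied by a $D\times\nu$ matrix with at most $D\nu^{1-\beta}$ nonzero entries in time $\bigo(D\nu^{1-\eps'}+\poly(\nu))$.
\end{lemma}

\begin{proof}
Put $k=\lceil6/\beta\rceil$, $r=\lceil2(k+2)/\beta\rceil$ and $a=\lceil\nu^{(1-\beta)/r}\rceil$. Let $S$ consist of the $f=a^{k+1}$ forms $\sum_{i\in[a]}y_{ij}z_{i\kappa}$, with $j\in[a]$ and $\kappa\in[a^k]$. Its rank is that of $\mm{a,a^k,a}$. By Theorem~\ref{th:mm} this is at most $R$, the largest power of two not exceeding $a^{k+1+1/k}$.

Apply Lemma~\ref{lem:scheme} with $r'=1$, $q=\Theta(a^{2/k})$, $\sigma=\lceil\nu/a^r\rceil$, and $Q$ so large that $\eta\le1/(k(k+2))$. Then $w=\bigo(a^{3r/k})=\bigo(\nu^{\beta/2})$ and $R=\bigo(\nu^{\beta/2})$. So the cost is $\softo(\nu^{\beta/2})$. With $D_0=Ba^{kr}=\poly(\nu)$, the size is
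\[
\softo\big(D_0(\nu a^{-1/k}+\nu^{1-\beta/2})\big).
\]
Put $\eps'=\frac13\min\big(\frac\beta2,\frac{1-\beta}{kr}\big)$. For large $\nu$, both the size and the number $D_0a^r$ of variables $z$ are at most $N=\lceil D_0\nu^{1-2\eps'}\rceil$.

After renaming indices, $S^{\otimes r}(\sigma,B)$ consists of the forms $T_{\kappa j}=\sum_{i\in[a^r]}y_{ij}z_{i\kappa}$, with $\kappa\in[D_0]$ and $j\in[\sigma a^r]$. The coefficients of the linear form $\sum_{\kappa,j}x_{\kappa j}T_{\kappa j}(\cdot,z)$ are the entries of the matrix product $zx$. Pad the given matrices, and cut the inner dimension into $G=\lceil D/D_0\rceil$ groups. The pieces of the first matrix serve as $z^1,\dots,z^G$, and the pieces of the sparse one as $x^1,\dots,x^G$. Lemma~\ref{lem:evaluate}(ii), with $N^\delta\le\nu^{\eps'}$, computes the product in time $\softo(D\nu^{1-\beta/2})+\bigo(D\nu^{1-\eps'}+\poly(\nu))$.
\end{proof}

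\begin{proof}[Proof of Theorem~\ref{th:long}]
Take $Q=80$, $\theta=0.003$, $\gamma=0.05$ and $\lambda=0.2$ as before. Let $\eps'$ be given by Lemma~\ref{lem:onesided} for $\beta=\theta/4$, and put $\eps=\min(\eps'/2,\gamma\theta/6)$.

The indices of weight at most $n^{1/2-\eps}$ take time $\bigo(Mn^{1/2-\eps}+n^2)$ by the naive algorithm. At most $2Mn^{-1/2-2\eps}$ indices have weight above $s=n^{1/2+2\eps}$. By~\eqref{eq:long} they take time $\bigo(Mn^{1/2-\eps}+\poly(n))$.

Apply Theorem~\ref{th:reduction} to the remaining $D\le2Mn^{\eps-1/2}$ indices. Apart from the products, it takes time
\[
\bigo\big(Mn^{1/2+5\eps-\gamma\theta}+Mn^{1/4+3\eps}+\poly(n)\big),
\]
which is within our bound. Transposing a product if necessary, we may assume $a_1\le a_3$, and hence $a_1\le1+0.6\,\theta$. Pad its second factor to $\nu=\Theta(n^{1+\theta})$ columns, and let $D'=\lceil D/n^\theta\rceil$. We have $\nu^{1-\beta}\ge n^{1+0.7\theta}$ for large $n$. So the first factor has at most $\nu^{1-\beta}$ rows, and the second has $\bigo(Ds\,n^{1/4})\le D'\nu^{1-\beta}$ nonzero entries. By Lemma~\ref{lem:onesided}, all the products together take time
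\[
\bigo\big(D'\nu^{1-\eps'}\log^2n+\poly(n)\big)=\bigo\big(Dn^{1-\eps'}+\poly(n)\big)=\bigo\big(Mn^{1/2-\eps}+\poly(n)\big).\qedhere
\]
\end{proof}

\section{Conclusion}

Theorem~\ref{th:reduction} has a consequence in linear algebra. Halving the rank of a generic $n\times n$ matrix requires changing $\Omega(n^2)$ entries~\cite{Val77}. One might expect $K$ diagonal copies of it to require $\Omega(Kn^2)$ changes. This fails by a polynomial factor.

\begin{corollary}
\label{cor:rigid}
Let $Z$ be any $n\times n$ matrix over a field of characteristic zero, and let $K=\lceil n^{0.003}\rceil$. Then $I_K\otimes Z$ is the sum of a matrix of rank $\softo(K^{0.6}n)$ and a matrix with $\bigo(K^{0.95}n^2)$ nonzero entries.
\end{corollary}

\begin{proof}
Let $A$ and $B$ be $n\times K$ and $K\times n$ matrices of variables. The bilinear form $\sum_{\ell,\ell'}Z[\ell,\ell']\,(AB)[\ell,\ell']$ has matrix $I_K\otimes Z$. Decompose it as in the proof of Theorem~\ref{th:reduction}, whose identities hold over $\mathbb Q$, with $D=K$, $s=n$ and the numerical parameters above. A pair with $g_ig_j\ge g$ contributes rank $\bigo(nK/\max(g_i,g_j))=\bigo(nK^{0.6})$. The other pairs involve only the $\bigo(Kn^2K^{-0.05})$ enumerated products of variables.
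\end{proof}

Several questions remain. Can all pairs Hamming distances for $d=n$ be computed in time $\bigo(n^{2.5})$? Is the Yuster--Zwick bound optimal for $\mu\le13/8$, where the exchange of dimensions in Theorem~\ref{th:reduction} no longer pays? Can pattern matching on long texts be done in time $m^{\eps}$ per text symbol, for every $\eps>0$? By the completeness results of~\cite{GLU17}, a faster algorithm for Hamming distance in any of these settings would serve the entire class.

\end{document}
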